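\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{co}[defi]{Corollary}
\newtheorem{re}[defi]{Remark}

\subjclass{30C65, 57M12, 57N15}
\title{Quasiregular mappings with Cantor branch sets in dimensions at least six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The branch set of a quasiregular mapping consists of the points at
which the mapping is not a local homeomorphism. A problem recorded by
Heinonen asks which values its topological dimension can take. For
every $n\ge 6$ we construct a mapping $S^n\to S^n$ of bounded length
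distortion, and hence a quasiregular one, whose branch set is a Cantor
set. It follows that every integer $k$ with $0\le k\le n-6$ is the
dimension of the branch set of such a mapping.
\end{abstract}

\maketitle

\section{Introduction}
A non-constant continuous mapping $f$ between connected oriented
Riemannian $n$-manifolds is {\it quasiregular} if it is of class
$W^{1,n}_{loc}$ and $|Df|^n\le {\rm const}\cdot J_f$ almost everywhere.
It has {\it bounded length distortion} (is BLD) if it is Lipschitz and
$J_f$ is bounded below by a positive constant almost everywhere
\cite{mv}. BLD mappings are quasiregular, and by Reshetnyak's theorem
quasiregular mappings are discrete and open. The {\it branch set} $B_f$
is the set of points at which $f$ is not a local homeomorphism.

Chernavskii and V\"ais\"al\"a proved that $\dim B_f\le n-2$ for every
discrete open mapping (see \cite{va}). Church and Hemmingsen \cite{ch}
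raised the question whether a non-empty branch set can be smaller. The
double suspension theorem gives discrete open mappings with
$\dim B_f=n-4$ for $n\ge5$ (see \cite{ct}, \cite{he}), but it gives no
control of their distortion. Problem~2 of Heinonen's ICM address
\cite{he} asks for the possible values of $\dim B_f$ when $f$ is
quasiregular. Heinonen and Rickman \cite{hr} for $n=3$, and Pankka and
Wu \cite{pw} for $n=4$, constructed quasiregular mappings whose branch
sets {\it contain} wild Cantor sets. Aaltonen and Pankka \cite{ap}
showed that $\dim B_f<n-2$ forces the local monodromy groups to be
perfect. We know of no published quasiregular mapping with
$0\le\dim B_f<n-2$.

We show that for every $n\ge6$ there is a BLD mapping $S^n\to S^n$ of
degree $11$ whose {\it whole} branch set is a Cantor set. Thus the least
possible dimension of a non-empty branch set is zero. Since the mapping
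is BLD, we can multiply it by the identity of $\R^k$, and so all the
values $0,1,\dots,n-6$ occur.

Here is the plan of the proof. We use Daverman's wild Cantor sets
\cite{d1}, which are defined by nested contractible manifolds built from
an acyclic $2$-complex. We call these manifolds blocks. We prove that

1) a block can be subdivided so that all the smaller blocks meet a given
hyperplane in a standard way;

2) consequently, the nested blocks can be chosen to have finitely many
shapes up to similarity, with a prescribed number of pieces and a
prescribed ratio at each step;

3) there are two nested systems of this kind such that the complement of
the first Cantor set is an $11$-fold covering of the complement of the
second.

By 2) the two systems can be realized with the same ratio, and then the
covering extends to a BLD mapping. The description of a block as a union
of two balls is that of Ancel and Guilbault \cite{ag}. The proof of 1)
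adapts Siebenmann's method for ends of manifolds \cite{si}. It also uses
Stallings' induction on the singular set \cite{st} and a lifting lemma in
the spirit of Hausmann and Vogel \cite{hv}.

\begin{re}
{\rm Throughout the paper $n\ge6$. The symbol $\dim$ means topological
dimension, and ``acyclic'' refers to integral homology.}
\end{re}

\section{Blocks}
We use general position, handle theory and the $s$-cobordism theorem as
in \cite{rs}, and the following known results.

(A) A homeomorphism between the boundaries of two compact contractible
$n$-manifolds extends to the manifolds. This follows from the
generalized Poincar\'e conjecture and the $h$-cobordism theorem.

(B) (Kirby--Siebenmann \cite{ks}.) A homeomorphism between contractible
open PL (smooth) $n$-manifolds is isotopic to a PL homeomorphism (a
diffeomorphism). A homeomorphism between compact PL $n$-manifolds
$X\to X_1$ which is PL on $\partial X$ is isotopic rel $\partial X$ to a
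PL one if $H^3(X,\partial X;\Z/2)=0$.

(C) (Edwards--Kirby \cite{ek}.) An isotopy through open embeddings of a
neighborhood of a compact set in a manifold without boundary agrees on
this set with a compactly supported ambient isotopy.

(D) (Edwards, see \cite{d2}.) A proper cell-like mapping of an
$n$-manifold without boundary onto a finite-dimensional metric space
with the disjoint discs property can be approximated by homeomorphisms,
with respect to any open cover of the target.

\begin{lem}\label{emb}
Let $N$ be an oriented parallelizable PL $n$-manifold which is a regular
neighborhood of a finite connected $2$-complex, with $H_1(N)=0$. Let $M$
be an oriented PL $n$-manifold. If $N$ is acyclic or $M$ is
parallelizable, then any finitely many mappings $N\to M$ are homotopic
to disjoint orientation preserving PL embeddings into $\inte M$. These
are unique up to an ambient isotopy with compact support in $\inte M$.
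The existence holds also in dimension $5$.
\end{lem}

\begin{proof}
In both cases the tangent bundle of $M$ pulls back to a trivial bundle.
The structure group has $\pi_1=\Z/2$ and $\pi_2=0$, and
$H^1(N;\Z/2)=0$. Hence each mapping is covered by exactly one homotopy
class of orientation preserving bundle isomorphisms. By immersion theory
\cite{hp} it is homotopic to an orientation preserving immersion, unique
up to regular homotopy. In general position the immersions embed the
$2$-dimensional cores disjointly if the dimension is at least $5$, and
the regular homotopies are isotopies near the cores if it is at least
$6$. It remains to shrink $N$ towards its core.
\end{proof}

Until the end of Section 4 we fix a finite acyclic $2$-dimensional
polyhedron $K\subset S^{n-1}$. Let $A$ be its regular neighborhood and
put $B=S^{n-1}\setminus\inte A$. By Alexander duality and general
position $B$ is contractible. Put
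$$N=A\times[-1,1],\qquad C=D_-\cup (B\times[-1,1])\cup D_+,$$
where the $n$-ball $D_\pm$ is attached by identifying $B\times\{\pm1\}$
with $B\subset S^{n-1}=\partial D_\pm$. Then $C$ is a contractible
manifold and $\partial C=\partial N$.

Given mappings $\psi_1,\dots,\psi_m:K\to K$, choose disjoint embeddings
$\iota_j:N\to\inte N$ homotopic to them as in Lemma \ref{emb}, and put
$$X(\psi_1,\dots,\psi_m)=N\setminus\bigcup\inte\iota_j(N).$$
Each boundary component is parametrized by $\partial N$, and the manifold
is unique up to a homeomorphism respecting the parametrizations. We
write $X_m$ if every $\psi_j$ is the identity. Since $K$ has codimension
at least $3$, the inclusions of $\partial N$ and of
$X(\psi_1,\dots,\psi_m)$ into $N$ induce isomorphisms on $\pi_1$.

\begin{defi}
{\rm A {\it block} is a compact contractible $n$-manifold $V\subset\R^n$
with bicollared boundary, together with a homeomorphism
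$\partial N\to\partial V$. It is a PL block if this parametrization and
the bicollar are PL. We say that $V$ {\it splits} into blocks
$V_1,\dots,V_m$ if these are disjoint, lie in $\inte V$, and the
parametrizations extend to a homeomorphism
$X_m\to V\setminus\bigcup\inte V_j$.}
\end{defi}

Splitting is transitive, and it is preserved by open embeddings of a
neighborhood of $V$ into $\R^n$. By (C) it is also preserved when a
neighborhood of $\bigcup V_j$ is moved by an isotopy inside $\inte V$.
If we remove a collar from $V$, we get a splitting into one block $V^-$.
By (A) and (B) this block can be moved to a PL one. Passing to a thin
neighborhood of a spine, we can also make its volume arbitrarily small.

The manifold $X(\psi_1,\dots,\psi_m)$ has the homology of a sphere with
holes. Hence by (B) the homeomorphism in the definition can be taken PL
when all the blocks are PL.

\begin{re}\label{fill}
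{\rm Suppose that the images of $\psi_1,\dots,\psi_m$ normally generate
$\pi_1(K)$. Filling the inner boundary components of
$X(\psi_1,\dots,\psi_m)$ with copies of $C$, we get an acyclic simply
connected manifold. So by (A) every block contains $m$ disjoint blocks
with complement $X(\psi_1,\dots,\psi_m)$. In particular every block
splits into any given number of blocks.}
\end{re}

The next lemma is essentially due to Daverman \cite{d1}.

\begin{lem}\label{small}
Every block splits into PL blocks of arbitrarily small diameter.
\end{lem}

\begin{proof}
Split $V$ into two blocks, split each of these into two, and so on. We
get blocks $V_w$ indexed by binary words. Let $q:V\to Q$ collapse the
intersection of each infinite nested sequence to a point. These
intersections are cell-like, and their images form a Cantor set
$\mathcal Z$. The space $Q\setminus\mathcal Z$ is a union of copies of
$X_2$, so $Q$ is finite-dimensional. The diameters of the sets
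$U_w=q(V_w)$ tend to zero as $|w|\to\infty$.

All three boundary components of $X_2$ carry its fundamental group.
Hence, for any $z\in U_w\cap\mathcal Z$, a loop in $\partial U_w$ can be
pushed through successive copies of $X_2$ towards $z$. It is therefore
contractible in $(U_w\setminus\mathcal Z)\cup\{z\}$.

Take a mapping of a disc into $Q$ and a large $l$. Over each $U_w$ with
$|w|=l$, push the $1$-skeleton into $\partial U_w$ and fill the $2$-cells
as above. The new mapping meets $\mathcal Z\cap U_w$ at most in one
prescribed point. For two discs we prescribe different points, and we
remove the remaining intersections by general position in
$Q\setminus\mathcal Z$. This proves the disjoint discs property.

By (D) there is a homeomorphism $h:V\to Q$ equal to $q$ on $\partial V$.
Each $U_w$ is contractible, being a finite-dimensional cell-like image of
$V_w$. So the sets $h^{-1}(U_w)$ with $|w|=l$ form a splitting of $V$
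into small blocks. Replace each of them by a PL block inside it.
\end{proof}

\section{Hyperplane sections}
A {\it marked space} is a polyhedron $Y$ with a family of mappings
$K\to Y$, called markings. Let $Y^+$ be $Y$ with a cone attached along
each marking. As $K$ is acyclic, $Y\to Y^+$ is a plus construction. It
preserves homology with any local coefficients on $Y^+$, and repeating a
marking up to homotopy does not change the homotopy type of $Y^+$. A
mapping $F\to Y$ is {\it marked} if it takes markings to markings up to
homotopy. It then induces a mapping $F^+\to Y^+$.

\begin{lem}\label{lift}
Let $F\to Y$ be marked. Let $E$ be obtained from $F^+$ by attaching
finitely many cells of dimension at most $j$, and let $F^+\to Y^+$ be
extended to $E$. Then we can add to $F$ finitely many cells of dimension
at most $j$ and finitely many markings, and get a marked extension
$F_1\to Y$ such that $F_1^+$ is homotopy equivalent to $E$, compatibly
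with the mappings from $F^+$ and to $Y^+$.
\end{lem}

\begin{proof}
It is enough to treat one $j$-cell $D$. Using a mapping cylinder, we can
assume that $F\subset Y$ and that the markings of $F$ are among those of
$Y$. After a homotopy of the mapping $(D,\partial D)\to(Y^+,F^+)$ we have
a decomposition $D=D_0\cup D_1$ into submanifolds with the following
properties. The pair $(D_0,D_0\cap\partial D)$ goes to $(Y,F)$, each
component of $D_1$ goes to one cone, and $D_0\cap D_1$ goes to the bases
of the cones by a mapping $v:D_0\cap D_1\to K$.

Since $K$ is connected, $v$ extends over the $1$-skeleton of $D_1$.
Since the cones are contractible, a further homotopy transfers a
neighborhood of this skeleton to $D_0$. Now $D_1$ and
$D_1\cap\partial D$ retract by deformation onto dual skeleta of
dimensions at most $j-2$ and $j-3$.

Put $\widehat D=D_0\cup(D_1\times K)$, where $x\in D_0\cap D_1$ is
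identified with $(x,v(x))$. Let $\widehat S$ be the part lying over
$\partial D$. These spaces have the homotopy types of complexes of
dimensions at most $j$ and $j-1$. Projecting $D_1\times K$ to $K$ and
applying the markings, we get a mapping
$(\widehat D,\widehat S)\to(Y,F)$. Let $F_1=F\cup_{\widehat S}\widehat D$,
with a new marking $\{x\}\times K$ for each component of $D_1$.

The projection $(\widehat D,\widehat S)\to(D,\partial D)$ commutes up to
homotopy with the mappings to $(Y^+,F^+)$, again because the cones are
contractible. Its fibers are acyclic. So the induced mapping
$F_1^+\to E$ is a homology equivalence for all local coefficients. By
van Kampen's theorem it is an isomorphism on $\pi_1$. Hence it is a
homotopy equivalence.
\end{proof}

\begin{defi}
{\rm A block $V$ {\it crosses} the hyperplane $\{x_n=t\}$ if its
parametrization extends to a homeomorphism $h:C\to V$ such that, for some
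$\delta>0$ and some embedding $e:B\to\R^{n-1}$,
$$h(b,s)=(e(b),t+s)\qquad\text{for } b\in B,\ |s|\le\delta,$$
and $V$ has no other points with $|x_n-t|\le\delta$.}
\end{defi}

\begin{theo}\label{cross}
Let $H\subset\R^{n-1}$ be a compact connected PL $(n-1)$-manifold and put
$W=H\times(-1,1)$. Consider finitely many disjoint PL blocks which form a
splitting of a block and miss $\partial H\times[-1,1]$. After splitting
them further and moving them by a PL homeomorphism of $\R^n$ with compact
support in $W$, we can achieve that every block meeting $H\times\{0\}$
lies in $W$ and crosses $\{x_n=0\}$. If one of the original blocks lies
in $W$, we can achieve that at least one block crosses.
\end{theo}

\begin{proof}
Split repeatedly those blocks which meet $H\times\{\pm1\}$ into PL blocks
whose diameters tend to zero. The blocks which lie in $W$ at some stage
form a locally finite family in $W$. All the modifications below have
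compact support in $W$, so they can be carried out at a finite stage.

Replace each block of this family by a copy of $N$. We get an oriented PL
manifold $M$, marked by the cores of these copies, with $M^+\simeq W$.
Splitting a block replaces one copy of $N$ by several copies inside it
and does not change $M$. We look for a hypersurface in $M$. We may move
the copies by an ambient isotopy, because this is the same as moving the
hypersurface by the inverse isotopy.

Put $\pi=\pi_1(H)$ and $k=\lceil n/2\rceil$, so that $3\le k\le n-3$.
Homology and cohomology are taken with coefficients in $\Z\pi$-modules.
They do not change when copies of $N$ are exchanged for blocks.

\vspace{2mm}
1) {\it A compact piece of $M$.} We construct a decomposition
$M=M_1\cup Z\cup M_2$ into a lower end, a compact submanifold and an upper
end, with frontiers $\Sigma_\nu=Z\cap M_\nu$ disjoint from the copies of
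$N$, such that
\begin{equation}\label{conn}
\pi_1(Z^+)\cong\pi,\qquad H_i(M_\nu,\Sigma_\nu)=0\quad\text{for } i\le k,\
\nu=1,2.
\end{equation}
Here $Z$ is marked by the copies which it contains. All submanifolds and
product structures are taken standard along $\partial H\times(-1,1)$.

Take a regular neighborhood of the union of $H\times[-t,t]$ with the
blocks that meet it, and add the relatively compact components of its
complement. This gives a decomposition $M=Y_1\cup Z_0\cup Y_2$. For $t$
close to $1$ the piece $Z_0$ contains any prescribed copy of $N$.

Let $Y=Y_\nu$ and $\Sigma=Y\cap Z_0$. The pair $(Y^+,\Sigma)$ has the
homotopy type of the corresponding pair in $W$, hence of a finite pair.
By Lemma \ref{lift} there are a compact marked polyhedron
$F\supset\Sigma$ and a marked mapping $f:F\to Y$, identical on $\Sigma$,
such that
\begin{equation}\label{F}
\dim(F\setminus\Sigma)\le k\qquad\text{and}\qquad F^+\to Y^+
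\text{ is $k$-connected}.
\end{equation}

We can arrange that $f$ is an embedding. In general position
$f(F\setminus\Sigma)\subset\inte Y$, and the singular set of $f$ has
dimension $j\le 2k-n\le1$. Up to homotopy, $f(F)$ is obtained from $F$ by
attaching cells of dimension at most $j+1$. By (\ref{F}) the mapping
$f(F)^+\to Y^+$ can be deformed rel $F^+$ into $F^+$. Attaching the track
of this deformation to $f(F)^+$, we get a space $E\simeq F^+$ over $Y^+$.
The new cells have dimension at most $j+2\le k$.

Apply Lemma \ref{lift} to $E$. We get a polyhedron $F_1\supset f(F)$
which again satisfies (\ref{F}). In general position rel $f(F)$, the
singular set of $F_1\to Y$ has dimension at most $(j+2)+k-n\le j-1$. So
after at most two such steps we have an embedding.

Let $Z$ be the union of $Z_0$ with regular neighborhoods of the two
embedded polyhedra. For each of their markings we split off a new copy of
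$N$ in its homotopy class, and we move this copy into $Z$ so that it
represents the marking. We move the other copies in $Y_\nu$ off $Z$. This
is possible by Lemma \ref{emb}, since $k+2<n$. Now $Z^+\to M^+$ is
$k$-connected, and (\ref{conn}) follows by excision.

\vspace{2mm}
2) {\it A middle level in $Z$.} Put $U=Z\cup M_2$. Let $H_t=H\times\{t\}$
be a level of $W$ above $\Sigma_2$, and let $R\subset W$ be the cobordism
between $\Sigma_1$ and $H_t$. We have $H_*(W,H_t)=0$. Hence duality,
excision and (\ref{conn}) give, for all coefficients and all $i>k$,
\begin{equation}\label{dual}
H^i(U,\Sigma_1)=H^i(R,\Sigma_1)=H_{n-i}(R,H_t)=H_{n-i+1}(M_1,\Sigma_1)=0.
\end{equation}

Take an ordered handle decomposition of $Z$ on $\Sigma_1$, and let
$\mathcal S_*$ be its chain complex over $\Z\pi$. Let $\mathcal T_*$ be
the finite based chain complex of $(R,\Sigma_1)$. It is chain equivalent
to that of $(U,\Sigma_1)$. By (\ref{conn}) and (\ref{dual}), the mapping
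cone of $\mathcal S_{\le k}\to\mathcal T_*$ has no homology in degrees
$\le k$ and no cohomology in degrees $>k+1$. So it is chain equivalent to
one finitely generated stably free module $P$, placed in degree $k+1$
(compare \cite{wa}).

The connecting homomorphism sends $P$ into the cycles of $\mathcal S_k$.
It is a split injection, because the cokernel of
$\Hom(\mathcal S_k,P)\to\Hom(P,P)$ embeds in $H^{k+1}(\mathcal T_*;P)=0$.
Write $\mathcal S_k=P\oplus P'$. Then
\begin{equation}\label{sub}
(P'\to\mathcal S_{k-1}\to\dots\to\mathcal S_0)\longrightarrow\mathcal T_*
\end{equation}
is a chain equivalence.

A cancelling pair of handles of indices $k,k+1$ adds a free summand to
$P$, and a pair of indices $k-1,k$ adds one to $P'$. After adding enough
pairs, both modules are free and we can make two choices. First we choose
a basis of $P'$ for which (\ref{sub}) is simple. Then we choose a basis
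of $P$ so that the combined basis differs from the handle basis by a
product of elementary matrices. We realize the combined basis by sliding
$k$-handles.

Let $Z_1\subset Z$ be formed by a collar of $\Sigma_1$, the handles of
index less than $k$ and the $k$-handles belonging to $P'$. Let $M_0$ be
its upper boundary. Both parts of $Z$ are obtained from a collar of $M_0$
by attaching handles of index at least $3$. Hence $\pi_1(M_0)=\pi_1(Z)$,
and each marking of $Z$ is homotopic into $M_0$. We apply Lemma
\ref{emb} first in $M_0$ and then in $Z$. It allows us to assume that the
copies of $N$ in $Z$ are products $A_j\times[-1,1]$ in a bicollar
$M_0\times[-1,1]$, where the $A_j$ are disjoint copies of $A$.

\vspace{2mm}
3) {\it Straightening.} Now put the blocks back. By the definition of
$C$, the bicollar of $M_0$ turns into a bicollar $H'\times[-1,1]\subset W$,
where $H'$ is $M_0$ with each $A_j$ replaced by $B$. It meets each block
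coming from $Z$ in $B\times[-1,1]\subset C$ and misses all the other
blocks. Moreover, $\pi_1(H')=\pi_1(Z^+)\cong\pi$.

Let $R'\subset R$ be the cobordism between $H'$ and $H_t$. Since
$H'\to W$ is an isomorphism on $\pi_1$, van Kampen's theorem gives
$\pi_1(R')\cong\pi$. The part of $R$ below $H'$ is obtained from $Z_1$ by
exchanging acyclic pieces on which the coefficients are constant. This
affects neither homology nor Whitehead torsion. As (\ref{sub}) is a
simple equivalence, the complex of $(R',H')$ is acyclic with zero
torsion. By duality $R'$ is an $s$-cobordism, and so it is a product.

Thus $R'$, extended a little by the bicollar of $H'$, is a collar of
$H_t$. By the uniqueness of collars, a PL homeomorphism of $W$ with
compact support, identical on $\partial H\times(-1,1)$, carries $H'$ to
$H\times\{0\}$ and makes the bicollar vertical near this level. This is
the required homeomorphism.
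\end{proof}

\section{Finitely many shapes}
We first show that stretching a block does not require new shapes.

\begin{lem}\label{stretch}
For every block $V$ there is a finite set of blocks $\E(V)$ with the
following property. For all integers $\lambda_1,\dots,\lambda_n\ge2$, the
block $\diag(\lambda_1,\dots,\lambda_n)V$ splits into at least
$\lambda_1\cdots\lambda_n$ translates of members of $\E(V)$.
\end{lem}

\begin{proof}
It suffices to prove the analogous statement for
$\Delta=\diag(1,\dots,1,\lambda)$. We can then apply it in the next
coordinate to each of the finitely many blocks obtained, and so on.

Take $\eta>0$ with $\eta\sqrt n<{\rm dist}(V^-,\partial V)$, and split
$V^-$ into PL blocks of diameter less than $\eta$. After a translation,
one of them misses the hyperplanes $\{x_n=j\eta\}$, $j\in\Z$. Let $\Omega$
be the interior of the union of those closed cubes of the grid
$\eta\Z^n$ which meet $V^-$. Then $V^-\subset\Omega\subset\inte V$.

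In the open layer $j\eta<x_n<(j+1)\eta$ the set $\Omega$ is a cylinder
over an open set $\Omega_j\subset\R^{n-1}$. The part of $V^-$ in the
closed layer projects into the interior of a compact PL manifold
$H\subset\Omega_j$. Apply Theorem \ref{cross} successively to all layers
and all components of these manifolds. We get a splitting of $V$ into
blocks contained in $\Omega$, and a number $\delta>0$, such that each
block either misses all the strips
$$|x_n-(j+\tfrac12)\eta|\le\delta,$$
or meets just one of them and crosses its middle hyperplane, with this
$\delta$. At least one block is of the second kind.

Let $\sigma:\R\to\R$ be the PL homeomorphism with
$\sigma(j\eta)=\lambda j\eta$ which is affine on the strips and has slope
$1$ outside them. Put $s={\rm id}\times\sigma$. The straight line isotopy
from the identity to $\Delta^{-1}s$ preserves $\Omega$. Hence the images
of our blocks under $s$ form a splitting of $\Delta V$. A block of the
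first kind is only translated by $s$. In a block of the second kind the
two ends are translated, and the tube between them becomes $e(B)\times J$,
where $J$ has length $(\lambda-1)\eta+2\delta$.

To split such a block, consider
$$T=D_+\cup(A\times[0,1])\cup D_-,$$
where the balls are attached along $A\subset\partial D_\pm$. This
manifold has the homotopy type of the suspension of $A$, so it is
contractible. Also $\partial T=\partial(B\times[0,1])$. By (A) we can fix
a homeomorphism $T\to e(B)\times[0,\eta/2]$ which is standard on the
boundary. Place $\lambda-1$ translates of it in the tube, with period
$\eta$, starting at distance $\delta$ from the bottom.

The block now consists of $\lambda$ copies of $C$, joined in a row by
copies of $A\times[0,1]$. In other words, it is obtained from
$N=A\times[-1,1]$ by replacing $\lambda$ disjoint subcylinders
$A\times J_i$ with copies of $C$. Removing a collar from each copy, we get
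a splitting into $\lambda$ blocks. Up to translation the first block, the
last block and the intermediate blocks give three blocks, which do not
depend on $\lambda$.
\end{proof}

Next we make the finite set independent of $V$. If $\E$ is a set of
blocks, an {\it $\E$-block of size $c$} is the image of a member of $\E$
under a similarity of ratio $c$.

\begin{lem}\label{univ}
There is a finite set of blocks $\E$ with the following property. For
every block $V$ there is $\kappa>0$ such that, for all sufficiently small
$c>0$, the block $V$ splits into at least $\kappa c^{-n}$ $\E$-blocks of
size $c$.
\end{lem}

\begin{proof}
Fix a block $V_0$, put $\E_0=\E(V_0^-)$, and take a ball which contains
all members of $\E_0$ in its interior. There is $\epsilon>0$ such that
$w(E)$ splits into the single block $E^-$ whenever $E\in\E_0$ and $w$ is
$\epsilon$-close to the identity in the $C^1$ norm on this ball. Indeed,
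for small $\epsilon$ the straight line isotopy $w_t$ satisfies
$w_t^{-1}(E^-)\subset\inte E$ for all $t$. Take a finite set
$\mathcal O\subset O(n)$ which is sufficiently dense in terms of
$\epsilon$ and the ball, and put
$$\E=\bigcup\{\E(O_0E^-):\ O_0\in\mathcal O,\ E\in\E_0\}.$$

Let $V$ be any block. By (A), (B) and (C), it splits into one block
$g(V_0^-)$, where $g:\inte V_0\to\inte V$ is a diffeomorphism. By Lemma
\ref{stretch}, for each integer $\lambda\ge2$ it therefore splits into
blocks $g(y+\lambda^{-1}E)$ with $E\in\E_0$. The points $y$ are within
$O(1/\lambda)$ of $V_0^-$. Hence the mappings
$$w_y(x)=\lambda\, Dg(y)^{-1}\big(g(y+x/\lambda)-g(y)\big)$$
tend to the identity in $C^1$ on our ball, uniformly in $y$, as
$\lambda\to\infty$. Fix a large $\lambda$.

For each of the finitely many points $y$ write $Dg(y)=O_1\Delta O_2$,
where $O_1,O_2$ are orthogonal and $\Delta$ is diagonal and positive.
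Choose $O_0\in\mathcal O$ nearest to $O_2$. Let $\lambda_1,\dots,\lambda_n$
be the integer parts of the entries of $\Delta/(\lambda c)$, and put
$\Delta_0=\lambda c\diag(\lambda_1,\dots,\lambda_n)$. Then
$$g(y+x/\lambda)=g(y)+c\,O_1\diag(\lambda_1,\dots,\lambda_n)\,O_0\,w(x),$$
where $w=O_0^{-1}\Delta_0^{-1}\Delta O_2w_y$. For small $c$ this $w$ is
$\epsilon$-close to the identity. So $w(E)$ splits into $E^-$. By Lemma
\ref{stretch}, the block $g(y+\lambda^{-1}E)$ splits into at least
$\lambda_1\cdots\lambda_n$ $\E$-blocks of size $c$. This number is at
least a constant times $c^{-n}$.
\end{proof}

We can also prescribe the number of blocks.

\begin{lem}\label{count}
There is a finite set of PL blocks $\E^*$ with the following property.
For every block $V$, every sufficiently small $\theta>0$ and every
integer $m\ge m(V,\theta)$, the block $V$ splits into exactly $m$
$\E^*$-blocks of size $(\theta/m)^{1/n}$.
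\end{lem}

\begin{proof}
Choose $\E^*$ so that each member of $\E$ splits both into one and into
two members of $\E^*$. Put $c=(\theta/m)^{1/n}$. It is enough to split
$V$ into $\E$-blocks of size $c$ whose number lies in $[m/2,m]$.

Let $v$ be the least volume of a member of $\E$. Let $\kappa$ be a
constant which works in Lemma \ref{univ} for $V$ and for all members of
$\E$, and let $\theta<\kappa^2$. Split $V$ into $\E$-blocks
$V_1,\dots,V_p$ of size $c_1$, with $p\ge\kappa c_1^{-n}$. We take $c_1$
so small that each $V_i$ has volume at most $\theta v/2$. Split each
$V_i$ into one block $V_i'$, so that the total volume of the $V_i'$ is
less than $\theta v$.

For large $m$ all the blocks $V_i$ and $V_i'$ split into $\E$-blocks of
size $c$. Each $V_i$ gives at least $\kappa(c_1/c)^n$ of them, so together
the $V_i$ give more than $m$. By comparison of volumes, each $V_i$ gives
at most $m/2$, and together the $V_i'$ give fewer than $m$. Replace $V_i$
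by $V_i'$ for one index after another. The first time the total is at
most $m$, it is at least $m/2$.
\end{proof}

\begin{defi}
{\rm Let $X$ be a compact PL $n$-manifold with boundary components
$P_0,\dots,P_l$ and PL homeomorphisms $\iota_j:P_0\to P_j$. A
{\it realization of $X$ with ratio $c<1$} consists of compact PL
$n$-manifolds $V_w\subset\R^n$ and PL embeddings $h_w:X\to\R^n$, indexed
by the finite words in $\{1,\dots,l\}$, such that:

1) $V_{w1},\dots,V_{wl}$ are disjoint and lie in $\inte V_w$;

2) $h_w(X)=V_w\setminus\bigcup_j\inte V_{wj}$, $h_w(P_0)=\partial V_w$
and $h_{wj}|_{P_0}=h_w\circ\iota_j$;

3) the words fall into finitely many {\it types}, and for $v,w$ of the
same type there is a similarity $S$ of ratio $c^{|v|-|w|}$ with
$h_{vu}=S\circ h_{wu}$ for all words $u$.}
\end{defi}

\begin{theo}\label{real}
Suppose that the images of $\psi_1,\dots,\psi_r:K\to K$ normally generate
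$\pi_1(K)$. Let $X=X(\psi_1,\dots,\psi_1,\dots,\psi_r,\dots,\psi_r)$,
where each $\psi_i$ occurs $m$ times. If $\theta>0$ is sufficiently small
and $m\ge m(\theta)$, then $X$ has a realization with ratio
$c=(\theta/m)^{1/n}$.
\end{theo}

\begin{proof}
By Remark \ref{fill}, each $E\in\E^*$ contains $r$ blocks with complement
$X(\psi_1,\dots,\psi_r)$. These are finitely many blocks in all, so Lemma
\ref{count} applies to all of them with the same $\theta$ and $m$. Thus
$E$ contains $rm$ $\E^*$-blocks of size $c$, and the parametrizations
extend to a homeomorphism of $X$ onto their complement. By (B) we can take
it PL.

Fix these data for each $E\in\E^*$, including the $rm$ similarities.
Start from any member of $\E^*$ and iterate. The type of $w$ is the member
of $\E^*$ of which $V_w$ is the image.
\end{proof}

\section{A covering of degree eleven}
Let $G=SL_2(11)$. By \cite{cr} this perfect group has a presentation with
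as many relations as generators. Its presentation complex $K$ is
therefore acyclic. The group $G$ acts doubly transitively on $11$ points,
with stabilizer $G'\cong SL_2(5)$. Let $K'\to K$ be the corresponding
covering. Then $H_1(K')=0$, but $H_2(K')$ is free of rank $10$. We kill
this homology by a self-mapping.

\begin{lem}\label{phi}
There is a mapping $\varphi:K\to K$, identical on the $1$-skeleton, whose
lift $\varphi':K'\to K'$ induces zero on $H_2(K')$.
\end{lem}

\begin{proof}
Let $C_2\to C_1\to C_0$ be the chain complex of the universal covering,
and put $\Pi=\pi_2(K)\subset C_2$. We have $\Q[G/G']=\Q\oplus L$, where
$L$ is absolutely irreducible of dimension $10$. Let $\Pi_L$ be the
$L$-isotypic part of $\Pi\otimes\Q$. Since $H_2(K)=0$, the group
$H_2(K';\Q)$ is the space of $G'$-coinvariants of $\Pi_L$.

For every $u\in\Hom_G(C_2,\Pi)$ there is a mapping $K\to K$, identical on
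the $1$-skeleton, which acts on $C_2$ as $1-u$. Let $I\subset\Z$ be the
ideal of those integers by which some such $u$ acts on $\Pi_L$. We have
to show that $I=\Z$.

Let $z\in\Z G$ be central with augmentation zero. Multiplication by $z$
is chain homotopic to a chain mapping which vanishes on $C_0$ and $C_1$.
Its component in degree $2$ is a homomorphism $C_2\to\Pi$ equal to $z$ on
$\Pi$. The elements of order $4$ in $G$ form a conjugacy class of size
$110$, and so do the elements of order $3$. They fix $3$ and $2$ of the
$11$ points, so their traces on $L$ are $2$ and $1$. Hence the sums
$\sum(1-g)$ over these classes act on $L$ as $88$ and $99$. Thus
$11\in I$.

It remains to find, over the $11$-adic integers, a homomorphism $u$ which
is the identity on $\Pi_L$. Let $S_i$ be the simple $G$-module of
dimension $i$ in characteristic $11$, and let $P(S_i)$ be its projective
cover. By \cite[Section 7]{al}, $P(S_1)$ is uniserial with factors
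$S_1,S_9,S_1$, and $P(S_9)$ has layers $S_9$, $S_1\oplus S_3$, $S_9$. So
the minimal projective resolution of the trivial module begins with
$P(S_1)$, $P(S_9)$, $P(S_3)$. The same holds for the $11$-adic lifts.
Consequently
$$\Pi\otimes\Z_{11}=\Omega\oplus P,$$
where $\Omega$ embeds in the lift of $P(S_3)$ and $P$ is a direct summand
of $C_2\otimes\Z_{11}$.

The permutation module is projective, since $11$ does not divide $|G'|$.
It has dimension $11$, so it equals $P(S_1)$. Hence the reduction of $L$
has only the factors $S_1$ and $S_9$. By Brauer reciprocity $L$ does not
occur in the lift of $P(S_3)$. So a projection of $C_2\otimes\Z_{11}$
onto $P$ is the identity on $\Pi_L$.
\end{proof}

\begin{lem}\label{factor}
There are a finite acyclic $2$-complex $K_0$ and mappings
$\beta:K_0\to K'$ and $\alpha_1,\dots,\alpha_r:K'\to K_0$ such that every
$\beta\circ\alpha_i$ is homotopic to $\varphi'$, and the images of the
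mappings $\alpha_i\circ\beta$ generate $\pi_1(K_0)$.
\end{lem}

\begin{proof}
The Poincar\'e homology sphere $\Sigma$ has fundamental group $G'$. Give
it a cell structure with one $3$-cell, and let $K_1$ be the $2$-skeleton.
Then $K_1$ is acyclic. Let $s\in\pi_2(K_1)$ be the attaching class of the
$3$-cell. Choose $a:K'\to K_1$ and $b:K_1\to K'$ inducing the identity of
$G'$. Let $J\subset\Z G'$ be the augmentation ideal. By the naturality of
Hopf's exact sequence, the Hurewicz homomorphism $\Pi\to H_2(K')$ is onto,
with kernel
$$\Pi_0=J\Pi+b_*\pi_2(K_1).$$

If we change $b$ on the $2$-cells by a cochain with values in $\Pi$, then
$b_*(s)$ changes by the value of its coboundary on the $3$-cell. By
Poincar\'e duality $H^3(\Sigma;\Pi)=\Pi/J\Pi$, so these values fill
$J\Pi$. Hence there are $b_1,\dots,b_r:K_1\to K'$, all inducing the
identity of $G'$, such that the groups $(b_i)_*\pi_2(K_1)$ generate
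$\Pi_0$. Let $K_0$ be the wedge of $r$ copies of $K_1$ and put
$\beta=\bigvee b_i$.

Both $\varphi'$ and $b_i\circ a$ induce the identity on $\pi_1$ and zero
on $H_2$. Make them agree on the $1$-skeleton. Their difference cochain
takes values in $\Pi$, and its image in
$$H^2(K';H_2(K'))=\Hom(H_2(K'),H_2(K'))$$
is zero. So after a change by a coboundary it takes values in
$\Pi_0=\beta_*\pi_2(K_0)$. Regard $a$ as a mapping into the $i$-th summand
of $K_0$, and modify it on each $2$-cell by a corresponding element of
$\pi_2(K_0)$. This gives $\alpha_i$ with $\beta\circ\alpha_i\simeq\varphi'$.
The image of $\alpha_i\circ\beta$ on $\pi_1$ is the $i$-th free factor of
$\pi_1(K_0)$.
\end{proof}

\section{Main result}

\begin{theo}\label{main}
For every $n\ge6$ there is a BLD mapping $F:\R^n\to\R^n$ for which
$|F(x)|$ is comparable to $|x|$, and which extends to a BLD mapping
$S^n\to S^n$ of degree $11$ whose branch set is a Cantor set.
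\end{theo}

\begin{proof}
1) {\it Two realizations.} Let $N$ and $N_0$ be the manifolds of Section
2 for the complexes $K$ and $K_0$ of Section 5. Let $p:N'\to N$ be the
$11$-fold covering. Take disjoint embeddings
$\iota_1,\dots,\iota_{rm}:N\to N$ homotopic to $\varphi$. They lift to
embeddings $\iota_j':N'\to N'$ homotopic to $\varphi'$, and
$\iota_j'(N')=p^{-1}(\iota_j(N))$. Put
$$X=N\setminus\bigcup\inte\iota_j(N),\qquad
X'=N'\setminus\bigcup\inte\iota'_j(N').$$
Then $p:X'\to X$ is an $11$-fold covering and
$p\circ\iota'_j=\iota_j\circ p$.

Represent $\beta$ by an embedding $N_0\to N'$. Represent each $\alpha_i$
by $m$ embeddings $N'\to N_0$, all $rm$ of them disjoint. The
compositions are homotopic to $\varphi'$. By Lemma \ref{emb}, after an
isotopy of $\beta$ they coincide with the $\iota_j'$. Write
$X'=Y_1\cup Y_2$, where
$$Y_1=N'\setminus\inte\beta(N_0),\qquad
Y_2=\beta(N_0)\setminus\bigcup\inte\iota_j'(N').$$
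Then $X_0=Y_2\cup\bigcup\iota_j'(Y_1)$ is the manifold of Theorem
\ref{real} for the complex $K_0$ and the mappings
$\psi_i=\alpha_i\circ\beta$. Likewise $X$ is the manifold of that theorem
for $K$ and $\psi_1=\dots=\psi_r=\varphi$. Take $\theta<1/r$ small and then
$m$ large. We get realizations of $X$ and of $X_0$ with the same ratio
$c=(\theta/m)^{1/n}$.

The realization of $X_0$ gives one of $X'$. For a word $w$, take the copy
of $Y_2$ belonging to the word $1w$, together with the adjacent copy of
$Y_1$ which surrounds it. As the type of $w$ we take the last letter of
$1w$ together with the type of the rest of this word. We denote the
realizations of $X$ and $X'$ by $(V_w,h_w)$ and $(V'_w,h'_w)$.

\vspace{2mm}
2) {\it The mapping on a compact piece.} The sets
$$\mathcal Z=\bigcap_l\bigcup_{|w|=l}V_w,\qquad
\mathcal Z'=\bigcap_l\bigcup_{|w|=l}V'_w$$
are Cantor sets whose points correspond to infinite words. They have
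measure zero, because $rmc^n=r\theta<1$. Define
$f:V'_\emptyset\to V_\emptyset$ by
$$f=h_w\circ p\circ(h'_w)^{-1}\quad\text{on } h'_w(X'),$$
and send each point of $\mathcal Z'$ to the point of $\mathcal Z$ with the
same word. The formulas agree on common boundaries, and
$f^{-1}(V_w)=V_w'$. Outside $\mathcal Z'$ the mapping $f$ is an $11$-fold
PL covering of $V_\emptyset\setminus\mathcal Z$. Every neighborhood of a
point of $\mathcal Z'$ contains some $V'_w$, on which $f$ is not
injective. So $B_f=\mathcal Z'$.

The two realizations have the same ratio and finitely many types. Hence,
up to orthogonal factors, the derivatives of the affine pieces of $f$ form
a finite set of invertible matrices.

Let $x\in\mathcal Z'$ and $y\ne x$, and let $w$ be the longest word with
$x,y\in V'_w$. There are letters $i,j$ with $x\in V'_{wij}$ and
$y\notin V'_{wi}$. So $|x-y|$ lies between
${\rm dist}(V'_{wij},\partial V'_{wi})$ and ${\rm diam}\,V'_w$. Both
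numbers are comparable to $c^{|w|}$. The same argument applies to $f(x)$
and $f(y)$, with the same word. Thus, with uniform constants,
\begin{equation}\label{comp}
|f(x)-f(y)|\asymp|x-y|\qquad(x\in\mathcal Z',\ y\in V'_\emptyset).
\end{equation}
In particular the pointwise Lipschitz constant of $f$ is bounded on all of
$V'_\emptyset$.

\vspace{2mm}
3) {\it Extension to the sphere.} Choose words $w$ and $wu$, with $u$
non-empty, which have the same type in each of the two realizations. Let
$S$ and $S'$ be the corresponding similarities. They have the same ratio
$c^{|u|}$, and $f\circ S'=S\circ f$ on $V'_w$. Their fixed points are the
points of $\mathcal Z$ and $\mathcal Z'$ with the word $wuu\dots$. We
translate both to the origin. Then $0\in\inte V_w'$, so the increasing
sets $S'^{-l}(V'_w)$ exhaust $\R^n$, and similarly for $S^{-l}(V_w)$. Put
$$F=S^{-l}\circ f\circ S'^{\,l}\quad\text{on } S'^{-l}(V'_w),\qquad
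l=0,1,2,\dots$$

These formulas define a mapping $F:\R^n\to\R^n$ with branch set
$$B_F=\bigcup_l S'^{-l}(\mathcal Z'\cap V'_w).$$
Outside this set $F$ is an $11$-fold covering of $\R^n\setminus F(B_F)$.
Its pointwise Lipschitz constant is bounded everywhere, so $F$ is
Lipschitz. Moreover, $|J_F|$ is bounded below almost everywhere. The closed
set $B_F$ is zero-dimensional, so its complement is connected and $J_F$
has a constant sign. After composing with a reflection if necessary, $F$
is BLD.

By (\ref{comp}) we have $|F(x)|\asymp|x|$. Hence $F$ extends to $S^n$ by
$F(\infty)=\infty$. The factor $(1+|x|^2)/(1+|F(x)|^2)$ is bounded above
and below, so the extension is BLD in the spherical metric. It has degree
$11$, and its branch set is $B_F\cup\{\infty\}$. This set is compact,
perfect and zero-dimensional, that is, a Cantor set.
\end{proof}

\begin{co}
For every $n\ge6$, the least possible dimension of a non-empty branch set
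of a quasiregular mapping $S^n\to S^n$ is zero. $\square$
\end{co}

\section{Branch sets of positive dimension}
The product of a quasiregular mapping with an identity mapping need not be
quasiregular. For BLD mappings this difficulty does not arise.

\begin{theo}
Let $0\le k\le n-6$. There is a BLD mapping $S^n\to S^n$ whose branch set
has topological dimension $k$.
\end{theo}

\begin{proof}
Let $F:\R^{n-k}\to\R^{n-k}$ be given by Theorem \ref{main}, and put
$\Phi(x,y)=(F(x),y)$ for $y\in\R^k$. Then $\Phi$ is BLD and
$|\Phi(z)|\asymp|z|$. As before, it extends to a BLD mapping of $S^n$.
The branch set of the extension is $(B_F\times\R^k)\cup\{\infty\}$, which
has dimension $k$.
\end{proof}

\begin{re}
{\rm Winding mappings give the value $n-2$. So for $n\ge6$ the only values
in Heinonen's problem which are not decided here are $n-5$, $n-4$ and
$n-3$. Our method does not apply for $n\le5$, since Lemma \ref{emb} and
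Theorem \ref{cross} need $n\ge6$.}
\end{re}

\end{document}
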